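\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Op}{\mathcal{U}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\MLS}{\mathrm{MLS}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\DA}{\mathrm{DA}_{\mathrm{ct}}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
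\newcommand{\gr}{\mathrm{gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\red}{\mathrm{red}}

\title{The motivic Galois group and open subsets of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Nori's motivic Galois group is the automorphism group of the geometric fundamental groupoids of the open subsets of the affine line and plane, and that curves do not suffice. We deduce the motivic analogue of the Ihara/Oda--Matsumoto conjecture in its original form, for groups and outer homomorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
In the 1980's Ihara asked whether the absolute Galois group of $\Q$ can be recovered from the fundamental groups on which it acts. Oda and Matsumoto conjectured that it is the full automorphism group of the functor sending a variety to its geometric \'etale fundamental group. This is now a theorem of Pop, see \cite{Pop} and also \cite{Top}. The theorem has two notable features:
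\begin{enumerate}
\item Very few varieties are needed. In particular, their dimension can be bounded.
\item There are no base points. Homomorphisms are taken up to conjugation, and no coherence is required of the conjugating elements.
\end{enumerate}

The motivic version of the problem replaces the Galois group by Nori's motivic Galois group $G_k$ of a field $k\subset\C$. The profinite completion of $\pi_1(X(\C))$ is replaced by the Tannaka group $\pi(X)$ of the local systems of geometric origin. Ayoub \cite{Ay} proved that $G_k$ is the automorphism group of $X\mapsto\pi(X)$, provided that one takes smooth varieties of all dimensions and works $2$-categorically, which amounts to keeping all base points and the paths between them. As far as we know, it has remained open whether either of the two features survives in the motivic setting.

We show that both do. By Theorem~\ref{thm:plane}, $G_k$ is the automorphism group of the fundamental groupoids of the open subsets of $\A^1_k$ and $\A^2_k$, based at their $k$-rational points. By Theorem~\ref{thm:outer}, it is also the automorphism group of the functor $\pi$ to groups with outer homomorphisms, on the open subsets of affine spaces of dimension at most $4$. The same then holds on all smooth geometrically connected varieties (Corollary~\ref{cor:all}). For $k=\Q$ this is the literal translation of the conjecture of Oda and Matsumoto. All statements concern the points of $G_k$ with values in an algebraically closed field of characteristic zero.

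Dimension two is optimal in the first theorem. In Section~\ref{sec:curves} we use an elliptic curve without complex multiplication to build an automorphism of the fundamental groupoids of all curves over $\kb$ which is not motivic.

Our concern is surjectivity; the faithfulness of the action is taken from \cite{Ay}. We also follow Ayoub in passing from fundamental groups to cohomology through Artin neighbourhoods. The difficulty is that motives come from all dimensions, whereas our automorphism is only given on the plane. In Section~\ref{sec:surfaces} we extend it to all curves and surfaces. In Section~\ref{sec:admissible} we observe that the cohomology of an Artin neighbourhood can be effaced by universal extensions along curves, as in \cite{Be} and \cite{No}. The compatibility of such an extension with the automorphism can be tested on one-parameter families of curves, that is, on surfaces. This produces an automorphism of singular cohomology in every dimension. Section~\ref{sec:galois} turns it into an element of $G_k$ by the universal property of Nori's category. In Section~\ref{sec:outer} we recover base points from outer data, using local monodromy on a moving line.

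\subsection*{Notation}
Throughout, $k$ is a subfield of $\C$ with algebraic closure $\kb\subset\C$, and $E$ is an algebraically closed field of characteristic zero. Varieties are smooth, separated and of finite type, but need not be connected. Local systems on $X$ are local systems of finite dimensional $E$-vector spaces on $X(\C)$. We write $\Op^n_k$ for the category of non-empty open subschemes of the $\A^m_k$ with $1\le m\le n$, with all $k$-morphisms between them.

\section{Geometric fundamental groupoids}\label{sec:groupoids}

Let $\MM_k$ be the category of Nori motives with rational coefficients and $G_k$ its Tannaka group for the Betti realisation. There is a surjection $G_k(E)\to\Gal(\kb/k)$ with kernel $G_{\kb}(E)$, see \cite[\S 9.1]{HMS}.

For a variety $X$ let $\MLS(X)$ be the tensor category of motivic local systems of \cite{IM} and \cite{Te}. Objects pulled back from $\MM_k$ are called constant. A local system is \emph{of geometric origin} if it is a subquotient of the realisation, with coefficients extended to $E$, of an object of $\MLS(X)$. These local systems form a category $\LS(X)$. We use the following facts.

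\begin{prop}[{\cite[\S 1.6]{Ay}, \cite{Ja}, \cite{JT}}]\label{prop:known}\leavevmode
\begin{enumerate}
\item We have $\LS(X)=\LS(X_{\kb})$. This category is stable under subquotients, extensions, tensor products, duals and pull-backs. It contains every local system which is of geometric origin on a dense open subset.
\item A local system which is a cohomology sheaf of a complex obtained from local systems of geometric origin by the six operations is of geometric origin.
\item If $X$ is geometrically connected and $x\in X(\kb)$, then the Tannaka group of $\LS(X)$ at $x$ is the base change to $E$ of the kernel of the map from the Tannaka group of $\MLS(X)$ to $G_k$.
\end{enumerate}
\end{prop}

The references work with rational coefficients. The passage to $E$ is harmless: $H^1$ commutes with extension of scalars, and a simple object of $\LS(X)$ is a direct summand of one defined over $\Q$.

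\begin{defn}
The groupoid $\Pi(X)$ has objects $X(\kb)$. The arrows from $x$ to $y$ form the affine $E$-scheme $\Pi(X)(x,y)$ of tensor isomorphisms between the fibre functors of $\LS(X)$ at $x$ and $y$. We put $\pi(X,x)=\Pi(X)(x,x)$, and we denote by $\Pi_k(X)$ the full subgroupoid on $X(k)$.
\end{defn}

The representations of $\Pi(X)$ are the objects of $\LS(X)$, and topological paths are Zariski dense in $\Pi(X)(x,y)$. Morphisms of groupoids are always given on arrows by morphisms of $E$-schemes. If $\theta$ is an automorphism of $\Pi(X)$ fixing the objects and $L\in\LS(X)$, then the \emph{twist} $L^\theta$ has the same fibres as $L$, with an arrow $\gamma$ acting as $\theta(\gamma)$.

\begin{lemma}\label{lem:elementary}\leavevmode
\begin{enumerate}
\item A morphism of geometrically connected varieties which is surjective on topological fundamental groups is faithfully flat on the schemes of arrows. This applies to dense open immersions.
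\item If $q:Y\to X$ is finite \'etale, $y\in Y(\kb)$ and $x'\in X(\kb)$, then
\[\coprod_{q(y')=x'}\Pi(Y)(y,y')\xrightarrow{\ \sim\ }\Pi(X)(q(y),x').\]
\item Every path between $\kb$-points of $X$ is homotopic to a composite of images of paths between $\kb$-points of curves. Each of these curves may be replaced by the members of an open cover.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from the density of paths. Every $L\in\LS(Y)$ is a summand of $q^*q_*L$. Hence $\pi(Y,y)$ is a closed subgroup of $\pi(X,q(y))$, namely the stabiliser of $y$. This gives (2). For (3) we may assume that $X$ is connected over $\kb$. A general linear curve section of an affine open subset is surjective on fundamental groups, and any two points are joined by a chain of curves. The last sentence is van Kampen's theorem.
\end{proof}

\subsection*{The Galois action}
Let $X$ be geometrically connected and $M\in\MLS(X)$. The sum of the fibres $M_x$ over a Galois orbit of $\kb$-points is the realisation of an object of $\MM_k$, which is a module over the Artin motive of the orbit. Hence an element $g\in G_k(E)$ with image $\sigma\in\Gal(\kb/k)$ induces tensor isomorphisms $g_x:M_x\otimes E\to M_{\sigma x}\otimes E$.

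By Proposition~\ref{prop:known}~(3), the arrows of $\Pi(X)$ are those isomorphisms of fibre functors of $\MLS(X)$ which are the identity on constant objects. Therefore
\[ g(\gamma)=g_y\,\gamma\,g_x^{-1},\qquad \gamma\in\Pi(X)(x,y),\]
defines an action of $G_k(E)$ on the functors $\Pi$ and $\Pi_k$.

\begin{thm}[Ayoub \cite{Ay}]\label{thm:faithful}
Let $k=\kb$. If $g\in G_k(E)$ acts trivially on $\Pi(X)$ for all connected varieties $X$, then $g=1$.
\end{thm}

This is the injectivity part of his theorem, which is formulated in terms of self-equivalences of $X\mapsto\LS(X)$. His group is identified with Nori's in \cite{CG}, and his equivariant local systems with $\MLS(X)$ in \cite{JT}.

\subsection*{Universal extensions}
An \emph{elementary fibration} is a morphism $f:Y=\bar Y\smallsetminus D\to X$, where $\bar Y\to X$ is a smooth projective family of geometrically connected curves and $D$ is finite \'etale and surjective over $X$. We always include in the data a closed subscheme $Z\subset Y$, also finite \'etale and surjective over $X$. The pair $(Y,Z)$ is then topologically locally trivial over $X$.

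An \emph{Artin neighbourhood} is the total space of a tower of elementary fibrations over $\kb$. They form a basis of the Zariski topology of every $\kb$-variety by \cite[XI 3.3]{SGA4}. Indeed, a subscheme $Z$ exists after shrinking the base around any given point.

\begin{lemma}\label{lem:universal}
Let $f:Y\to X$ be an elementary fibration and $W\in\LS(Y)$. There are $R(W)\in\LS(X)$ and an exact sequence
\[0\to W\to\widetilde W\to f^*R(W)\to0\]
in $\LS(Y)$, with a splitting over $Z$, such that:
\begin{enumerate}
\item Every extension of some $f^*Q$ by $W$ with a splitting over $Z$ is uniquely isomorphic to the pull-back of $\widetilde W$ along a unique map $Q\to R(W)$.
\item The construction commutes with base change.
\item The connecting map $R(W)\to R^1f_*W$ is surjective. Hence $R^1f_*W\to R^1f_*\widetilde W$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j$ be the inclusion of $Y\smallsetminus Z$ and put $R(W)=R^1f_*j_!j^*W$. An extension by $W$ with a splitting over $Z$ is the same as an extension by $j_!j^*W$. Since $f_*j_!j^*W=0$, we have
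\[\Hom(f^*Q,j_!j^*W)=0,\qquad \Ext^1(f^*Q,j_!j^*W)=\Hom(Q,R(W)).\]
The identity of $R(W)$ defines $\widetilde W$, and (1) follows. Both local systems are of geometric origin by Proposition~\ref{prop:known}. Local triviality gives (2). The fibre of the connecting map at $x$ is, up to sign, $H^1(Y_x,Z_x;W)\to H^1(Y_x,W)$. It is onto because $Z_x$ is finite.
\end{proof}

\section{From the plane to surfaces}\label{sec:surfaces}

An automorphism of the functor $\Pi_k$ on $\Op^2_k$ commutes with constant maps, so it fixes all objects. We extend it first to algebraic points and then to finite covers.

\begin{prop}\label{prop:points}
Every automorphism $\theta$ of $\Pi_k$ on $\Op^2_k$ extends uniquely to an automorphism of $\Pi$ on $\Op^2_k$. The extension acts on objects through an element of $\Gal(\kb/k)$.
\end{prop}
\begin{proof}
A \emph{prolongation} at $a\in U(\kb)$ consists of a point $a'\in U(\kb)$ and isomorphisms $t:\Pi(U)(x,a)\to\Pi(U)(x,a')$ for $x\in U(k)$, such that $t(\gamma\delta)=t(\gamma)\theta(\delta)$ for all arrows $\delta$ of $\Pi_k(U)$. It is determined by $t(\gamma)$ for a single path $\gamma$, and this value can be prescribed freely.

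A morphism $f$ of $\Op^2_k$ takes $t$ to a prolongation $f_*t$ at $f(a)$, defined by $(f_*t)(f\gamma)=f(t\gamma)$. At a rational point, $\theta$ itself is a prolongation. We call it \emph{standard}. Every $f_*$ preserves standard prolongations, and $f_*t$ is standard when $f$ is constant. If $f$ is finite \'etale, then $f_*$ is a bijection between the prolongations at $a$ and those at $f(a)$, by Lemma~\ref{lem:elementary}~(2).

Let $\alpha\in\kb$ have minimal polynomial $F$ over $k$. For small open neighbourhoods $\Omega$ of $0$ in $\A^1_k$, the map $F:F^{-1}(\Omega)\to\Omega$ is finite \'etale, and the $F^{-1}(\Omega)$ are cofinal among the neighbourhoods of $\alpha$. Let $t_\alpha$ be the prolongation at $\alpha$ for which $F_*t_\alpha$ is standard. It is compatible with shrinking $\Omega$. Its target $\alpha'$ is a root of $F$.

We claim that for a morphism $\psi:V\to U$ defined on a neighbourhood $V$ of $\alpha$, the prolongation $\psi_*t_\alpha$ depends only on $\psi(\alpha)$. Suppose that $\psi_0(\alpha)=\psi_1(\alpha)$, and put
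\[\Phi(s,x)=(s,F(x)),\qquad \Psi(s,x)=(1-s)\psi_0(x)+s\psi_1(x).\]
The map $\Psi$ is constant, with value in $U$, on $\A^1\times\{\beta\}$ for every root $\beta$ of $F$. As $\Phi$ is finite, there is an open $\Omega\subset\A^2$ containing $\A^1\times\{0\}$ such that $\Phi^{-1}(\Omega)$ is \'etale over $\Omega$ and $\Psi$ defines a morphism $\Phi^{-1}(\Omega)\to U$. For $i=0,1$ let $t_i$ be the image of $t_\alpha$ under $x\mapsto(i,x)$. Then $\Phi_*t_i$ is standard.

Let $\ell$ be the arrow from $(0,0)$ to $(1,0)$ coming from $\A^1\times\{0\}$. It is fixed by $\theta$ because $\A^1$ is simply connected. Denote its lift to $\A^1\times\{\beta\}$ by $\ell_\beta$. We have
\[t_1(\ell_\alpha\gamma)=\ell_{\alpha'}\,t_0(\gamma),\]
since $\Phi$ maps both sides to $\ell\,\theta(\Phi\gamma)$. Now $\Psi$ maps $\ell_\alpha$ and $\ell_{\alpha'}$ to identities. Hence $\Psi_*t_0=\Psi_*t_1$, which is the claim.

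Every $a\in U(\kb)$ has the form $\psi(\alpha)$. We put $t_a=\psi_*t_\alpha$. To see that this does not depend on $\alpha$, it suffices to compare $\alpha$ with an element $\beta$ such that $\alpha=h(\beta)$ for some $h\in k[x]$. The map $F\circ h$ agrees at $\beta$ with the constant map $0$. By the claim, $F_*h_*t_\beta$ is standard. Hence $h_*t_\beta=t_\alpha$, as required.

The $t_a$ are compatible with all morphisms and are standard at rational points. Thus $\gamma'\gamma^{-1}\mapsto t_b(\gamma')t_a(\gamma)^{-1}$ defines an endomorphism of $\Pi$ which extends $\theta$ and is an isomorphism on each scheme of arrows. Its action on $\A^1(\kb)$ fixes $k$ and commutes with the sum and product maps $\A^2\to\A^1$. It is therefore an element of $\Gal(\kb/k)$, which then gives the action on the objects of every $\Pi(U)$. Each step of the construction was forced, so the extension is unique.
\end{proof}

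\begin{lemma}\label{lem:cover}
Let $\theta$ be an automorphism of $\Pi$ on $\Op^2_k$ which fixes the objects. Let $q:C\to U$ be a finite \'etale morphism of $k$-varieties with $U\in\Op^1_k$. Then $\theta$ preserves the subschemes $\Pi(C)(a,b)\subset\Pi(U)(qa,qb)$. The resulting automorphism of $\Pi(C)$ commutes with every morphism $\psi:C\to U'$ with $U'\in\Op^2_k$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:elementary}~(1), both assertions can be checked over the members of an open cover of $U$. We may therefore assume that $\Oh(C)=\Oh(U)[y]/(F)$ with $F$ monic in $y$. The endomorphism
\[\Phi(x,y)=(x,F(x,y))\]
of $U\times\A^1$ is finite, and it is \'etale along $C=\Phi^{-1}(U\times\{0\})$. Extend $\psi$ to a morphism $\Psi$ from $U\times\A^1$ to the affine space containing $U'$. There is an open $\Omega\supset U\times\{0\}$ such that $\Omega'=\Phi^{-1}(\Omega)$ is \'etale over $\Omega$ and $\Psi(\Omega')\subset U'$.

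The morphisms $U\to\Omega$, $\Phi:\Omega'\to\Omega$ and $\Psi:\Omega'\to U'$ belong to $\Op^2_k$, so they commute with $\theta$. By Lemma~\ref{lem:elementary}~(2), $\Pi(C)(a,b)$ is the preimage in $\Pi(U)(qa,qb)$ of $\Pi(\Omega')(a,b)\subset\Pi(\Omega)(\Phi a,\Phi b)$. Hence it is preserved by $\theta$, and $C\to\Omega'$ commutes with $\theta$. So does $\psi=\Psi|_C$.
\end{proof}

\begin{prop}\label{prop:surfaces}
An automorphism $\theta$ of $\Pi$ on $\Op^2_k$ which fixes the objects extends uniquely to an automorphism of $\Pi$ on the category of all curves and surfaces over $\kb$ which fixes the objects.
\end{prop}
\begin{proof}
Call a pair $(C,q)$ as in Lemma~\ref{lem:cover} a \emph{chart}. Let $X$ be a curve or a surface over $k$. We look for an automorphism of $\Pi(X)$ which fixes the objects and commutes with all morphisms from charts. By a general linear projection, every point of a variety has an open neighbourhood which is finite \'etale over an open subset of an affine space. In particular curves are covered by charts, and Lemma~\ref{lem:elementary}~(3) shows that there is at most one such automorphism.

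Suppose first that $X$ is finite \'etale over some $U\in\Op^2_k$. We claim that $\gamma$ and $\theta(\gamma)$ induce the same bijection between fibres of $X$, for every arrow $\gamma$ of $\Pi(U)$. It suffices to take $\gamma$ in the image of a chart $C\to U$. In that case the claim is Lemma~\ref{lem:cover}, applied to $C$ and to $C\times_UX$. Thus $\theta$ restricts to $\Pi(X)$. The restriction commutes with a morphism from a chart, because this can be tested after composing with $X\to U$.

In general, cover $X$ by open subsets $X_i$ of this kind and let $L\in\LS(X)$. On $X_i\cap X_j$, the identity maps of the fibres define an isomorphism between the twists of $L|_{X_i}$ and of $L|_{X_j}$, as can be checked on charts. The twists therefore glue, and the result lies in $\LS(X)$ by Proposition~\ref{prop:known}~(1). We obtain a tensor endofunctor of $\LS(X)$ which commutes with the fibre functors. It is invertible, as the same construction applies to $\theta^{-1}$. This is the required automorphism of $\Pi(X)$.

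These automorphisms commute with all $k$-morphisms, again by testing on charts. Finally, a morphism of $\kb$-varieties is defined over a finite extension of $k$. It is then the restriction to a union of geometric components of a morphism of $k$-varieties. This gives the extension over $\kb$. It is independent of the models chosen, by functoriality.
\end{proof}

\section{Admissible local systems}\label{sec:admissible}

In this section $k=\kb$, and $\theta$ is an automorphism of $\Pi$ on all curves and surfaces which fixes the objects. We let it act trivially in dimension zero.

\begin{defn}
Let $X$ be a variety of any dimension and $L\in\LS(X)$. A \emph{$\theta$-twist} of $L$ is an object $L^\theta\in\LS(X)$, together with identifications $L^\theta_x=L_x$ for $x\in X(k)$, which induce $h^*L^\theta=(h^*L)^\theta$ for every morphism $h$ from a curve to $X$. We call $L$ \emph{admissible} if it has a $\theta^n$-twist for every $n\in\Z$. Let $\LS^\adm(X)$ be the full subcategory of admissible objects.
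\end{defn}

In dimension at most two every object is admissible. In general, Lemma~\ref{lem:elementary}~(3) shows that a family of maps between fibres is a morphism of local systems as soon as this is true on all curves. The same holds for families of subspaces. Hence twists are unique and functorial, and subquotients of admissible objects are admissible. So are sums, tensor products, duals and pull-backs.

Thus $\LS^\adm(X)$ is the category of representations of a quotient $\Pi^\adm(X)$ of $\Pi(X)$. Twisting defines an automorphism $\theta$ of $\Pi^\adm(X)$ which is natural in $X$.

\begin{lemma}\label{lem:key}
Let $f:Y\to X$ be an elementary fibration and let $W\in\LS(Y)$ be admissible. Then $f_*W$, $R^1f_*W$ and $\widetilde W$ are admissible. Their twists are obtained by applying the same constructions to $W^\theta$. The identification of $H^1(Y_x,W)$ with $H^1(Y_x,W^\theta)$ sends the class of an extension to the class of its twist.
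\end{lemma}
\begin{proof}
Assume first that $\dim X\le1$. Twisting is then an equivalence on each of $\LS(X)$, $\LS(Y)$ and $\LS(Z)$, and it commutes with the pull-backs between them. Hence it commutes with the right adjoint $f_*$ of $f^*$, and it preserves the universal property of Lemma~\ref{lem:universal}~(1). We get canonical isomorphisms
\[(f_*W)^\theta\cong f_*(W^\theta),\qquad R(W)^\theta\cong R(W^\theta),\qquad (\widetilde W)^\theta\cong\widetilde{W^\theta}.\]
All three constructions commute with base change. By the uniqueness in the universal properties, the restriction of these isomorphisms over a point $x\in X(k)$ is the corresponding isomorphism for $Y_x\to\{x\}$.

Now let $X$ be arbitrary. The isomorphisms for the curves $Y_x$ identify the fibres of $f_*W$, $R(W)$ and $\widetilde W$ with those of $f_*(W^\theta)$, $R(W^\theta)$ and $\widetilde{W^\theta}$. We have to check the defining property of a twist. For a curve $C\to X$, this is the first case applied to $Y\times_XC\to C$. A curve $C\to Y$ factors through the surface $Y\times_XC$, so the first case applies again.

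Finally, $R^1f_*W$ is the quotient of $R(W)$ by the classes of those extensions on the fibres which split. Twisting preserves this condition. The same arguments apply to all powers of $\theta$.
\end{proof}

\begin{lemma}\label{lem:efface}
Let $Y$ be an Artin neighbourhood, $W\in\LS^\adm(Y)$ and $c\in H^n(Y(\C),W)$ with $n>0$. There is a monomorphism $W\to W'$ in $\LS^\adm(Y)$ which kills $c$.
\end{lemma}
\begin{proof}
We use induction on the dimension, the case of a point being trivial. Let $f:Y\to X$ be the top step of the tower. The Leray spectral sequence gives an exact sequence
\[H^n(X,f_*\widetilde W)\to H^n(Y,\widetilde W)\to H^{n-1}(X,R^1f_*\widetilde W).\]
By Lemma~\ref{lem:universal}~(3), the image of $c$ vanishes in the last group. It therefore comes from a class $c'$ in the first. By Lemma~\ref{lem:key} and induction, $c'$ is killed by a monomorphism $f_*\widetilde W\to Q$ in $\LS^\adm(X)$. Take for $W'$ the push-out of $\widetilde W\leftarrow f^*f_*\widetilde W\to f^*Q$.
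\end{proof}

\subsection*{Cochains}
For a variety $Y$ and $W\in\LS^\adm(Y)$, let $A(Y,W)$ be the standard cochain complex of $\Pi^\adm(Y)$:
\[A^n(Y,W)=\prod_{y_0,\dots,y_n\in Y(k)}\Oh\Big(\prod_{i=1}^n\Pi^\adm(Y)(y_{i-1},y_i)\Big)\otimes W_{y_0}.\]
If $Y$ is connected, it computes the cohomology of a vertex group, as an affine group scheme. Let $C(Y,W)$ be the complex of cochains on those singular simplices of $Y(\C)$ whose vertices lie in $Y(k)$. It computes $H^*(Y(\C),W)$, since $Y(k)$ meets every component.

Evaluation on the edges of a simplex and composition with $\theta$ give maps of complexes
\[A(Y,W)\to C(Y,W),\qquad A(Y,W)\xrightarrow{\ \sim\ }A(Y,W^\theta).\]
Both are natural in $(Y,W)$ and respect cup products.

For a variety $T$ let $K(T)$ be the homotopy category of bounded complexes in the $\Q$-linear additive hull of the category of varieties smooth over $T$. For $M\in K(T)$ and $L\in\LS(T)$, apply $Y\mapsto C(Y,L|_Y)$ to $M$ and let $H(M,L)$ be the cohomology of the total complex in degree $0$.

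\begin{prop}\label{prop:cochains}
Let $T$ be a point or a curve. There are isomorphisms
\[\tau:H(M,L)\to H(M,L^\theta),\]
natural in $M\in K(T)$ and $L\in\LS(T)$, which commute with restriction to the fibres over $T(k)$. For $T$ a point and $L=E$ they respect the unit and external products.
\end{prop}
\begin{proof}
Let $Y$ be an Artin neighbourhood. The map $A(Y,-)\to C(Y,-)$ induces a morphism of $\delta$-functors on $\LS^\adm(Y)$ which is bijective in degree $0$. In both $\delta$-functors, every class of positive degree is killed by a monomorphism. For the first this holds for any affine group scheme, and for the second it is Lemma~\ref{lem:efface}. By dimension shifting, $A(Y,W)\to C(Y,W)$ is a quasi-isomorphism.

For arbitrary $Y$, regard $A(-,W)$ and $C(-,W)$ as complexes of presheaves on the Zariski site of $Y$. Let $A'(Y,W)$ and $C'(Y,W)$ be the global sections of the Godement resolutions of their sheafifications. There are natural multiplicative maps
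\[A'(Y,W)\to C'(Y,W)\leftarrow C(Y,W).\]
The first is a quasi-isomorphism because Artin neighbourhoods form a basis. The second is one because singular cohomology satisfies Zariski descent. The complexes $A'$ inherit natural multiplicative isomorphisms $A'(Y,W)\cong A'(Y,W^\theta)$. Applying them to the terms of $M$ gives $\tau$. Restriction to a fibre is a special case of naturality in $(Y,W)$.
\end{proof}

\section{The motivic Galois group}\label{sec:galois}

Let $\DA(T)$ be the category of constructible \'etale motives over $T$ with rational coefficients. It is obtained from $K(T)$ by taking a Verdier quotient, inverting the Tate object and splitting idempotents, see \cite{Ay2} and \cite{CD}. For $M\in\DA(k)$ let $h(M)$ be the cohomology in degree $0$ of the covariant Betti realisation. If $M\in K(k)$, then $H(M,E)=\Hom(h(M),E)$.

We need two facts from \cite[\S\S 1, 4]{BHP}, where the dual convention is used. First, $\MM_k$ is the quotient of Freyd's universal abelian category on $\DA(k)$ by the kernel of the exact extension of $h$. In particular, every Nori motive is a subquotient of some $h(M)$, and an automorphism of $h\otimes E$ extends uniquely to the fibre functor of $\MM_k$. Second, the K\"unneth maps $h(M)\otimes h(N)\to h(M\otimes N)$ are monomorphisms of Nori motives.

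Let $T$ be a curve and $M\in K(T)$. After shrinking $T$, the terms of $M$ are topologically locally trivial over $T$. The Nori motives $h(M_t)$ are then the fibres of a motivic local system $h_M$, because the Nori realisation commutes with pull-backs \cite{Tu}, \cite{JT}. By their definition in \cite{IM}, motivic perverse sheaves are subquotients of the perverse cohomology of objects of $\DA(T)$. Hence every object of $\LS(T)$ is, on a dense open subset, a subquotient of some $h_M\otimes E$.

\begin{prop}\label{prop:generic}
Let $k=\kb$ and let $\theta$ be as in Section~\ref{sec:admissible}. There is $g\in G_k(E)$ with the following property. For every curve $T$ and every $L\in\LS(T)$, there is a dense open $V\subset T$ such that $\theta(\gamma)$ and $g(\gamma)$ act in the same way on $L$ for all arrows $\gamma$ of $\Pi(V)$.
\end{prop}
\begin{proof}
For $M\in K(k)$ define an automorphism $g$ of $h(M)\otimes E$ by
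\[\tau(\varphi)=\varphi\circ g,\qquad\varphi\in H(M,E).\]
It is natural in $M$, so it passes to the Verdier quotient and to direct summands. It respects the K\"unneth maps, so it extends to negative Tate twists. By the first fact above, $g$ extends to an automorphism of the fibre functor of $\MM_k$. By the second, this is a tensor automorphism on the objects $h(M)$, and hence on their subquotients. Thus $g\in G_k(E)$.

It remains to treat $L=h_M\otimes E$, where $T$ is affine and the terms of $M$ are locally trivial. Restriction to fibres is the edge map of the Leray spectral sequence,
\[H(M,L')\to\Hom(L,L'),\qquad L'\in\LS(T).\]
It is surjective because $T(\C)$ has the homotopy type of a graph. Choose $\varphi\in H(M,L)$ mapping to $\id_L$. By Proposition~\ref{prop:cochains}, the image of $\tau(\varphi)$ is a morphism $L\to L^\theta$ whose fibre at $t\in T(k)$ is $g_t$. For $\gamma\in\Pi(T)(s,t)$ this says that $\theta(\gamma)g_s=g_t\gamma$ on $L$.
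\end{proof}

The open subset $V$ depends on $L$. The missing points are again controlled by a surface.

\begin{lemma}\label{lem:special}
Let $k=\kb$ and let $\theta$ be as in Section~\ref{sec:admissible}. Suppose that for every curve $C$ and every $L\in\LS(C)$, the identity maps of the fibres define an isomorphism $L\cong L^\theta$ on a dense open subset. Then $\theta=\id$.
\end{lemma}
\begin{proof}
The isomorphism extends uniquely to $u_L:L\to L^\theta$ on $C$. It is natural in $L$ and compatible with restriction to open subsets.

Let $C$ be connected and affine, $z\in C(k)$ and $X=C\smallsetminus\{z\}$. Let $Y\subset X\times C$ be the complement of the diagonal. The first projection $f:Y\to X$ is an elementary fibration, with $Z=X\times\{z\}$. Let $W$ be the pull-back of $L$ along the second projection, and put $N=R^1f_*W$. By Lemma~\ref{lem:key}, $u_L$ induces a morphism
\[N\to R^1f_*(W^\theta)=N^\theta.\]

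Let $x\in X(k)$, and let $P$ be an extension of the constant sheaf $E$ by $L$ on $C\smallsetminus\{x\}$. The isomorphism $u_P$ shows that $u_L$ maps the class of $P$ to the class of $P^\theta$. By the last assertion of Lemma~\ref{lem:key}, the displayed morphism is therefore the identity on \emph{every} fibre. In other words, $\theta(\gamma)$ and $\gamma$ act in the same way on $N$ for all arrows $\gamma$ of $\Pi(X)$.

The residue along the diagonal is a morphism $N\to L|_X$. It is surjective because $H^2(C,L)=0$. So $\theta(\gamma)$ and $\gamma$ act in the same way on $L|_X$. Any two points of a connected curve lie in an open subset of the form $X$. Hence $\theta$ is the identity on curves, and by Lemma~\ref{lem:elementary}~(3) also on surfaces.
\end{proof}

\begin{thm}\label{thm:plane}
For every subfield $k\subset\C$, the homomorphism
\[G_k(E)\to\Aut\big(\Pi_k|_{\Op^2_k}\big)\]
is bijective.
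\end{thm}
\begin{proof}
Suppose that $g$ acts trivially. By the uniqueness in Proposition~\ref{prop:points}, it acts trivially on $\Pi|_{\Op^2_k}$. In particular $g\in G_{\kb}(E)$. By the uniqueness in Proposition~\ref{prop:surfaces}, it acts trivially on all curves over $\kb$, hence on all varieties by Lemma~\ref{lem:elementary}~(3). Theorem~\ref{thm:faithful} gives $g=1$.

Conversely, let $\theta$ be an automorphism and extend it by Proposition~\ref{prop:points}. Since $G_k(E)$ surjects onto $\Gal(\kb/k)$, we may assume that the extension fixes the objects. Extend it further by Proposition~\ref{prop:surfaces}, and let $g\in G_{\kb}(E)$ be the element of Proposition~\ref{prop:generic}. Then $\theta\circ g^{-1}$ satisfies the hypothesis of Lemma~\ref{lem:special}. Hence $\theta=g$.
\end{proof}

\section{Outer automorphisms}\label{sec:outer}

The field $k$ is again arbitrary. We regard $X\mapsto\pi(X)$ as a functor from geometrically connected varieties to the category of affine group schemes over $E$, with homomorphisms taken up to conjugation by $E$-points. Fix an automorphism $(\theta_X)$ of this functor on $\Op^4_k$.

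A \emph{lift} on $X$ is an automorphism $\Theta_X$ of $\Pi_k(X)$ which fixes the objects and induces $\theta_X$. Lifts exist, as one sees by choosing paths from one base point to all the others. For a morphism of groupoids $F:\Pi_k(Y)\to\Pi_k(X)$ and a family $v$ of elements $v_y\in\pi(X,Fy)(E)$, we define
\[(v\cdot F)(\gamma)=v_{y'}F(\gamma)v_y^{-1},\qquad\gamma\in\Pi(Y)(y,y').\]
If $\Theta_X$ is a lift, then so is every $v\cdot\Theta_X$. Naturality of $(\theta_X)$ means that for every $f:Y\to X$ and all lifts, there is a family $v$ with $\Theta_Xf=v\cdot(f\Theta_Y)$. We want to choose the lifts so that $v$ can always be taken trivial.

Let $X\in\Op^2_k$, and let $P\subset X\times\A^m$ be open and non-empty, with $m\in\{1,2\}$. Let $p:P\to X$ be the projection. Its non-empty fibres $P_x$ over rational points belong to $\Op^2_k$.

\begin{defn}\leavevmode
\begin{enumerate}
\item A lift $\Theta_X$ is \emph{adapted to $P$} if there are lifts on $P$ and on all these fibres such that $p$ and the inclusions $P_x\to P$ commute with the lifts.
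\item We call $P$ a \emph{probe} if $m=1$ and the following holds for all $a\in P(k)$, with $x=p(a)$: an element of $\pi(P,a)(E)$ which centralises the image of $\pi(P_x,a)$ has trivial image in $\pi(X,x)$.
\end{enumerate}
\end{defn}

Adapted lifts always exist. Start with arbitrary lifts. The fibres partition $P(k)$, so we can modify $\Theta_P$ to commute with all inclusions. Now write $\Theta_Xp=v\cdot(p\Theta_P)$. Evaluating on arrows within a fibre shows that $v_a$ depends only on $p(a)$. Hence $v$ can be absorbed into $\Theta_X$.

\begin{lemma}\label{lem:probe}
Every $x_0\in X(k)$ lies in the image of a probe.
\end{lemma}
\begin{proof}
Choose $x_1\in X(k)$ different from $x_0$. If $\dim X=2$, let $B$ be the closure of $\A^2\smallsetminus X$ in the projective plane. In that case choose $x_1$ such that the line through $x_0$ and $x_1$ meets $B$ only transversally, at smooth affine points of its one-dimensional part. Put
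\[e(x,s)=(1-s)x+sx_1.\]
For a small open neighbourhood $V\subset X$ of $x_0$, the open subset
\[P=\{(x,s)\in V\times\A^1\mid e(x,s)\in X,\ s\neq0,1\}\]
is an elementary fibration over $V$, with $Z$ a constant section.

Let $L\in\LS(X)$ and $W=e^*L$, and consider the universal extension $\widetilde W$ on $P$. The local system $W$ extends across $s=0$ and $s=1$. The residues along these two sections are morphisms of local systems on $V$,
\[\rho_0:R(W)\to L|_V,\qquad\rho_1:R(W)\to L_{x_1},\]
where the second target is constant. They are surjective, because the fibres of $P$ remain affine when the two punctures are filled in.

Let $a\in P_x(k)$, and let $z\in\pi(P,a)(E)$ centralise the image of $\pi(P_x,a)$. For $i=0,1$ let $\lambda_i$ be a simple loop in $P_x(\C)$ based at $a$ and going around $s=i$. It acts trivially on $W_a$ and on $R(W)_x$. Its action on $\widetilde W_a$ is thus described by a map $\lambda_i-1:R(W)_x\to W_a$. This map is $\rho_i$ followed by an isomorphism, and it commutes with $z$.

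For $i=1$ we conclude that $z$ acts trivially on $W_a$, as it does on $L_{x_1}$. For $i=0$ we then conclude that $z$ acts trivially on $L_x$. Since $L$ was arbitrary, $p(z)=1$.
\end{proof}

\begin{lemma}\label{lem:adapted}
Let $f:Y\to X$ be a morphism in $\Op^2_k$. Let $\Theta_X$ and $\Theta_Y$ be adapted to probes $p:P\to X$ and $p':P'\to Y$. Then $\Theta_Xf=f\Theta_Y$ on all arrows between rational points of $V=p'(P')\cap f^{-1}(p(P))$.
\end{lemma}
\begin{proof}
We may assume that $V$ is not empty. Then $Q=P'\times_XP$ is a non-empty open subset of $Y\times\A^2$, and the projection $q:Q\to Y$ has image $V$. Let $\Theta'_Y$ be a lift adapted to $Q$. We fix auxiliary lifts on $P$, on $Q$ and on their fibres as in the definition. Let $\tilde f:Q\to P$ be the projection, and write $\Theta_P\tilde f=v\cdot(\tilde f\Theta_Q)$.

Let $a\in Q(k)$ lie over $y$, and put $x=f(y)$. Naturality for $Q_y\to P_x$ gives a second element $w_a$, this time in the image of $\pi(P_x,\tilde fa)$, which conjugates $\tilde f\Theta_Q(\delta)$ into $\Theta_P\tilde f(\delta)$ for all $\delta\in\pi(Q_y,a)$. The map $Q_y=P'_y\times P_x\to P_x$ is surjective on fundamental groups. Hence $w_a^{-1}v_a$ centralises the image of $\pi(P_x,\tilde fa)$. As $P$ is a probe and $p(w_a)=1$, we get $p(v_a)=1$. Therefore
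\[\Theta_Xfq=\Theta_Xp\tilde f=p\Theta_P\tilde f=p\tilde f\Theta_Q=fq\Theta_Q=f\Theta'_Yq.\]
By Lemma~\ref{lem:elementary}~(1), it follows that $\Theta_Xf=f\Theta'_Y$ on $V$. The same argument, applied to the projection $Q\to P'$ over $\id_Y$, gives $\Theta_Y=\Theta'_Y$ on $V$.
\end{proof}

\begin{thm}\label{thm:outer}
For every subfield $k\subset\C$, the homomorphism
\[G_k(E)\to\Aut\big(\pi|_{\Op^4_k}\big)\]
is bijective.
\end{thm}
\begin{proof}
Let $(\theta_X)$ be given and $X\in\Op^2_k$. By Lemma~\ref{lem:probe} and noetherianity, finitely many images $V_i$ of probes cover $X(k)$. They have a rational point in common. By Lemma~\ref{lem:adapted} for $f=\id$, lifts adapted to two probes agree on the intersection of their images. Hence there is a unique lift $\Theta_X$ which agrees on the image of every probe with every lift adapted to it. Indeed, its value on an arrow from the common point to a point of $V_i$ is prescribed, and this determines the rest.

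By Lemma~\ref{lem:adapted}, a morphism $f:Y\to X$ commutes with these lifts on a neighbourhood of each rational point of $Y$. Any two such neighbourhoods have a rational point in common, so $\Theta_Xf=f\Theta_Y$. By Theorem~\ref{thm:plane}, the $\Theta_X$ are induced by some $g\in G_k(E)$. Every $X\in\Op^4_k$ receives a morphism from an object of $\Op^1_k$ which is surjective on fundamental groups, namely a general line. Hence $g$ induces $\theta_X$ for all $X\in\Op^4_k$.

For injectivity, suppose that $g$ induces the trivial outer automorphisms. Then its action on $\Pi_k$ and the identity are both lifts adapted to every probe. By the uniqueness just shown, they agree on $\Op^2_k$. Hence $g=1$ by Theorem~\ref{thm:plane}.
\end{proof}

\begin{cor}\label{cor:all}
The group $G_k(E)$ is the automorphism group of the functor $\pi$ on the category of all smooth geometrically connected $k$-varieties.
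\end{cor}
\begin{proof}
We have to show that an automorphism $(\theta_X)$ which is trivial on $\Op^4_k$ is trivial. By restriction to a general line, it is trivial on all open subsets of affine spaces.

Let $X$ have positive dimension. Take a general linear projection of a projective model of degree $d\ge3$. It gives a dense open $X'\subset X$ and a finite \'etale map from $X'$ to an open subset $U$ of an affine space, with monodromy group $S_d$. Since $\theta_U$ is trivial, $\theta_{X'}$ is conjugation by an element of $\pi(U)(E)$ which normalises $\pi(X')$. The subgroup $S_{d-1}$ is its own normaliser in $S_d$, so this element lies in $\pi(X')$. Hence $\theta_{X'}$ is trivial, and so is $\theta_X$.
\end{proof}

\section{Curves}\label{sec:curves}

In this section $k=\kb$. To construct an automorphism of $\Pi$ on curves, it suffices to give elements $u_x\in\pi(C,x)(E)$ which are compatible with non-constant pointed morphisms. The formula
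\begin{equation}\label{eq:gauge}
\theta(\gamma)=u_y\,\gamma\,u_x^{-1},\qquad\gamma\in\Pi(C)(x,y),
\end{equation}
then commutes with all morphisms, including the constant ones.

Let $\pi^\red(C,x)$ be the Tannaka group of the semisimple objects of $\LS(C)$.

\begin{lemma}\label{lem:levi}
The projections $\pi(C,x)(E)\to\pi^\red(C,x)(E)$ have sections which are compatible with non-constant pointed morphisms.
\end{lemma}
\begin{proof}
Motivic local systems carry a weight filtration. The functor $\gr^W$ is an exact tensor functor which commutes with pull-backs, and its values have semisimple monodromy \cite{IM}, \cite{Te}. Choose a tensor splitting of the weight filtration on the Betti realisation of $\MM_k$. It exists because the splittings form a torsor under a pro-unipotent group.

We obtain isomorphisms $M_x\cong(\gr^WM)_x$, natural in $M\in\MLS(C)$ and in $(C,x)$. Through them, an element of $\pi^\red(C,x)(E)$ acts on the fibre functor of $\MLS(C)$, trivially on constant objects. By Proposition~\ref{prop:known}~(3), it defines an element of $\pi(C,x)(E)$.
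\end{proof}

Let $\mathfrak s(C,x)$ be the Lie algebra of the derived group of the identity component of $\pi^\red(C,x)$. It is a product of simple Lie algebras. A non-constant pointed morphism has image of finite index on topological fundamental groups. It therefore induces a projection onto some of the factors.

Fix an elliptic curve $A$ over $k$ without complex multiplication, and put $H=H^1(A,E)$. Consider the following data:
\begin{enumerate}
\item a non-constant morphism $(C',x')\to(C,x)$ from a connected pointed curve;
\item a non-isotrivial elliptic scheme $\mathcal E$ over $C'$;
\item an isogeny between $\mathcal E_{x'}$ and $A$.
\end{enumerate}
Monodromy gives a surjection $\mathfrak s(C',x')\to\mathfrak{sl}(H)$. We call a simple factor $\mathfrak g$ of $\mathfrak s(C,x)$ \emph{marked} if, for some such data, this surjection factors through an isomorphism $\mathfrak g\cong\mathfrak{sl}(H)$.

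\begin{lemma}\label{lem:marked}
The isomorphism $\mathfrak g\cong\mathfrak{sl}(H)$ does not depend on the data. A factor is marked if and only if it is marked after pull-back along a given non-constant pointed morphism.
\end{lemma}
\begin{proof}
Any two pointed curves over $(C,x)$ are dominated by a third. This gives the second assertion. It also reduces the first to the case of two elliptic schemes $\mathcal E_1$ and $\mathcal E_2$ over the same $(C',x')$.

Their local systems give the same representation of $\mathfrak g$, and both have connected monodromy group $\mathrm{SL}_2$. Hence they become isomorphic on a finite \'etale cover. By the theorem of the fixed part, the morphisms between the rational local systems form a Hodge structure. It has rank one and weight zero, so it is spanned by an isogeny, see \cite[4.1.2, 4.4.3]{De}. At the base point this isogeny gives an element of $\End(A)\otimes\Q=\Q$. The two identifications of $\mathfrak g$ with $\mathfrak{sl}(H)$ therefore differ by conjugation by a scalar.
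\end{proof}

\begin{thm}\label{thm:curves}
Let $k=\kb$. The functor $\Pi$ on the category of all curves over $k$ has an automorphism which is not induced by an element of $G_k(E)$. The same holds on $\Op^1_k$.
\end{thm}
\begin{proof}
Fix a non-zero nilpotent $n\in\mathfrak{sl}(H)$. Let $n_x\in\mathfrak s(C,x)$ have component $n$ in every marked factor and $0$ in the others. Let $u_x$ be the image of $\exp(n_x)$ under the section of Lemma~\ref{lem:levi}. By Lemma~\ref{lem:marked}, these elements are compatible with non-constant pointed morphisms. So \eqref{eq:gauge} defines an automorphism $\theta$. Suppose that it is induced by $g\in G_k(E)$.

Take for $C$ the base of the Legendre family, and for $x$ a point with fibre $A$. The maps $u_y^{-1}g_y$ form an automorphism of the first cohomology of the family. This local system is irreducible, so they are scalar. Hence $g$ acts on $H$ as a scalar multiple of $\exp(n)$.

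Now take $C=A$. The group $\pi(A,0)$ is commutative, so $\theta$ acts trivially on it. The universal extension of the constant local system $H^1(A,\Q)$ by $\Q$, split at $0$, is motivic: its fibre at $a\ne0$ is $H^1(A,\{0,a\};\Q)$. On its fibre $E\oplus H$ at $0$, the element $g_0$ acts as $1\oplus g$, and a loop acts through the corresponding linear form $H\to E$. Since $g_0$ commutes with all loops, $g$ is the identity on $H$. This contradicts $n\ne0$.

If $\theta$ agreed with some $g$ on $\Op^1_k$, it would do so on all finite \'etale covers by Lemma~\ref{lem:elementary}~(2), and hence on all curves.
\end{proof}

\begin{rem}
The automorphism \eqref{eq:gauge} is inner on every vertex group. It therefore says nothing about the functor $\pi$ of Section~\ref{sec:outer}. We do not know the smallest dimension for which Theorem~\ref{thm:outer} holds.
\end{rem}

\end{document}
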